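\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\dinv}{\mathsf{dinv}}
\newcommand{\aut}{\mathsf{aut}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\Fl}{\mathsf{Fl}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\gl}{\mathfrak{gl}}
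\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}

\title{Convex shuffle positivity and Hilbert schemes of plane curves at $qt=-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shuffle theorem has inspired two broad positivity conjectures. The first, due to Blasiak, Haiman, Morse, Pun and Seelinger and extending a conjecture of Negu\c{t}, concerns lattice paths under a convex curve. The second, due to Oblomkov, Rasmussen and Shende, identifies the weight polynomials of the Hilbert schemes of a plane curve singularity with Poincar\'e polynomials of link homology. We disprove both. Motivated by the appearance of Euler numbers in diagonal harmonics at $q=-1$, we evaluate generalised $q,t$-Catalan numbers near the hyperbola $qt=-1$, and find values that are too large for a polynomial with nonnegative coefficients. The passage to geometry is a formula valid for every plane curve over a finite field: on the generating function of flagged ideals, blowing down acts as the nabla operator. Its proof uses a new expansion of nabla, indexed by integer vectors of arbitrary sign.
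\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{shuffle theorem}, conjectured in \cite{HHLRU} and proved by Carlsson and Mellit \cite{CM18}, writes $\nabla e_n$ as a sum over labelled Dyck paths. It has been extended in two directions. One may decorate the paths, which leads to the Delta conjecture; a proof of its valley version was recently given in \cite{BGLQZ}. One may also change the boundary. Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS} obtained a shuffle theorem for paths under any line, and conjectured that Schur positivity persists under any \emph{convex curve}. One of the Schur coefficients in question is the \emph{generalised $q,t$-Catalan number} $F(b)$, where $b=(b_1,\dots,b_n)$ lists the vertical runs of the highest path. Negu\c{t} had conjectured that $F(b)\in\N[q,t]$ when $b_1\geq\dots\geq b_n\geq0$, and this is known for $n\leq4$ \cite{GHSR}.

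A second source of positivity is geometric. Let $C$ be a plane curve singularity, and let $C^{[l]}$ be the Hilbert scheme of ideals of colength $l$ in its local ring. Maulik \cite{Maulik} proved that the HOMFLY polynomial of the link of $C$ is given by the Euler characteristics of these schemes and of their nested versions. Oblomkov, Rasmussen and Shende \cite{ORS} conjectured that their \emph{weight polynomials} give the Khovanov--Rozansky homology of the link. In particular, these polynomials should have nonnegative coefficients.

Our starting point is the work of Corteel, Josuat-Verg\`es and Vanden Wyngaerd \cite{CJV}. They showed that $\langle\nabla e_n,h_1^n\rangle$ becomes a $t$-analogue of the Euler number $E_n$ at $q=-1$, and proposed to study such evaluations in a wider setting. We use these evaluations to test positivity. Any $P\in\N[q,t]$ satisfies
\begin{equation}\label{eq:test}
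|P(q,t)|\leq P(1,1)\qquad\text{for } |q|=|t|=1.
\end{equation}
For diagonal harmonics at $(q,t)=(-1,1)$, this reads $E_n\leq(n+1)^{n-1}$. We move along the hyperbola $qt=-1$ to the point $q=t=\ii$, and find that \eqref{eq:test} fails nearby for $F(b)$.

\begin{thm}\label{thm:negut}
Let $n\geq7$ and let $b_1>\dots>b_n>0$ be integers. For all sufficiently large $N$, the polynomial $F(Nb)$ has a negative coefficient. Hence Negu\c{t}'s conjecture and the convex curve conjecture \cite[Conjecture~7.1.1]{BHMPS} are false.
\end{thm}

Our main result connects $\nabla$ with Hilbert schemes. Let $f\in\F_Q[[x]][y]$ be monic of degree $n$. We attach to it a symmetric function $\cZ_f$, which counts the ideals of the curve $f=0$ together with a flag, the variable $t$ recording the colength (see Section~\ref{sec:curves}). Put $f^+=x^nf(x,y/x)$, so that $f=0$ is the strict transform of $f^+=0$ under the blow-up of the origin.

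\begin{thm}\label{thm:main}
For every prime power $Q$ and every monic $f\in\F_Q[[x]][y]$ of degree $n$, we have
\[
\omega\cZ_{f^+}=q^{-\binom n2}\,\nabla\,\omega\cZ_f,\qquad\text{where } qt=1/Q.
\]
\end{thm}

This determines the number of points of $C^{[l]}$ for every curve $\prod_i(y-\gamma_i(x))=0$ with distinct $\gamma_i\in\F_Q[[x]]$. The hyperbola $qt=-1$ now corresponds to $Q=-1$, and the same test applies.

\begin{thm}\label{thm:ors}
For all sufficiently large $N$, the singularity
\[
C:\quad (y-x^{N})(y-x^{2N})\cdots(y-x^{8N})=0
\]
has a Hilbert scheme $C^{[l]}$ whose weight polynomial has a negative coefficient. Hence the Oblomkov--Rasmussen--Shende conjecture \cite[Conjecture~2]{ORS} is false.
\end{thm}

Formulas like that of Theorem~\ref{thm:main} are predicted by conjectures in \cite{ORS,Cherednik,KTsai,KTrinh}. Its analogue at $t=1$ counts points of affine Springer fibres. That analogue follows from Waldspurger's work on Shalika germs \cite{Waldspurger}, as explained by Kivinen and Tsai \cite{KTsai}.

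Theorem~\ref{thm:negut} has a short proof, given in Section~\ref{sec:growth}. The proof of Theorem~\ref{thm:main} has two parts. In Section~\ref{sec:twosided} we turn a formula of Carlsson and Mellit for $\nabla$, which is a sum over $\N^n$, into a sum over $\Z^n$. In Section~\ref{sec:ideals} we show that blowing down acts linearly on suitable counts of ideals, and we recognise the new sum as the kernel of this linear map. Theorem~\ref{thm:ors} is deduced in Section~\ref{sec:conclusion}.

\section{The positivity conjectures}

We first fix our notation and state the two conjectures.

\subsection{Tableaux}

We identify the cell $(i,j)\in\N^2$ with the monomial $q^it^j$. A \emph{standard tableau} of size $n$ is a sequence of distinct cells $T=(z_1,\dots,z_n)$ whose initial segments are diagrams of partitions. We write $z^b=z_1^{b_1}\cdots z_n^{b_n}$.

\begin{defi}
For a partition $\nu$ and an addable cell $z$ of $\nu$, put
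\[
w(\nu,z)=\frac{\prod_{r}(1-qt\,r/z)}{\prod_{s\neq z}(1-s/z)},
\]
where $r$ runs over the removable cells of $\nu$ and $s$ over its addable cells. Put $w_T=\prod_{k=1}^n w(\{z_1,\dots,z_{k-1}\},z_k)$, and
\begin{equation}\label{eq:FG}
F(b)=\sum_T\frac{w_T\,z^b}{\prod_{k=2}^n(1-qt\,z_{k-1}/z_k)},\qquad\qquad G(b)=\sum_Tw_T\,z^b.
\end{equation}
\end{defi}

None of the binomials above is identically zero, and $w(\nu,z)$ has as many of them in its numerator as in its denominator. The first sum is the tableau formula of \cite{GHSR} with common factors cancelled. It is a polynomial for $b\in\N^n$, and $F(1,\dots,1)$ is the $q,t$-Catalan number.

\begin{example}
For $n=2$, we get $F(b_1,b_2)=(q^{b_2+1}-t^{b_2+1})/(q-t)$ and $G(b_1,1)=q+t-qt$.
\end{example}

\subsection{Symmetric functions}

We follow the notation of \cite{Haglund}, and set $M=(1-q)(1-t)$. The operator $\nabla$ multiplies the modified Macdonald polynomial $\Ht_\mu$ by the product of the cells of $\mu$, which also equals $\langle\Ht_\mu,e_n\rangle$. The matrix of $\nabla$ in the Schur basis has entries in $\Z[q,t]$ \cite{BGHT}. Macdonald's Pieri rule can be written \cite{GHXZ} as
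\[
e_1\Ht_\nu=\sum_{z\text{ addable}}z^{-1}w(\nu,z)\,\Ht_{\nu\cup\{z\}}.
\]
Iterating it gives
\begin{equation}\label{eq:Gnabla}
G(b)=\big\langle\nabla^{b_n}e_1\nabla^{b_{n-1}-b_n}e_1\cdots\nabla^{b_1-b_2}e_1,\;e_n\big\rangle,
\end{equation}
where each operator acts on everything to its right.

\subsection{Plane curves}\label{sec:curves}

Let $\F=\F_Q$ and $O=\F[[x]]$. For an endomorphism $A$ of a finite-dimensional $\F$-vector space $E$, put
\[
\Fl_A[X]=\sum_{0=E_0\subseteq E_1\subseteq\cdots}\ \prod_{i\geq1}X_i^{\dim E_i/E_{i-1}},
\]
where the sum is over the chains of $A$-stable subspaces with union $E$. This is a symmetric function because the Hall algebra is commutative \cite[Chapter~II]{Macdonald}.

\begin{defi}
For a monic $f\in O[y]$ of degree $n$, let $R_f=O[y]/(f)$ and
\[
\cZ_f=\sum_{I}t^{\dim R_f/I}\;\Fl_{y\,|\,I/xI}[X],
\]
where $I$ runs over the ideals of $R_f$ of finite colength.
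\end{defi}

Thus $\cZ_f$ has degree $n$, and $\langle\cZ_f,h_n\rangle$ counts the ideals of $R_f$ by colength. For $c\in O$, and for $f,g$ coprime modulo $x$, we have
\begin{equation}\label{eq:mult}
\cZ_{y-c}=\frac{e_1}{1-t},\qquad\qquad \cZ_{fg}=\cZ_f\,\cZ_g.
\end{equation}
The second identity comes from the Chinese remainder theorem.

\begin{example}
The curve $y^n=x$ has one ideal of each colength, and $\cZ_{y^n-x}=h_n/(1-t)$. Theorem~\ref{thm:main} therefore gives
\[
\omega\cZ_{y^n-x^{dn+1}}=q^{-d\binom n2}\,\frac{\nabla^de_n}{1-t}.
\]
For the cusp $y^2=x^3$, we recover the familiar count of ideals $(1+Qt^2)/(1-t)$.
\end{example}

\subsection{The statements}

\begin{conj}[Negu\c{t}, see \cite{GHSR}]\label{conj:negut}
If $b_1\geq\dots\geq b_n\geq0$, then $F(b)\in\N[q,t]$.
\end{conj}

The convex curve conjecture predicts that the symmetric function $D_b\cdot1$ of \cite{BHMPS} is Schur positive whenever $b$ encodes the highest path under a convex curve. Since $F(b)=\langle D_b\cdot1,e_{|b|}\rangle$, it implies Conjecture~\ref{conj:negut} \cite[Section~7]{BHMPS}.

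The \emph{weight polynomial} of a complex variety $V$ is
\[
\mathfrak w(V)=\sum_{j,k}(-1)^{j+k}u^k\dim\mathrm{Gr}^W_kH^j_c(V).
\]

\begin{conj}[\cite{ORS}, part of lowest $a$-degree]\label{conj:ors}
For a complex plane curve singularity $C$, the series $\sum_ls^{2l}\,\mathfrak w(C^{[l]})$ is, up to a monomial, the Poincar\'e series of the lowest $a$-degree of the unreduced Khovanov--Rozansky homology of the link of $C$.
\end{conj}

All we need about this homology is that a Poincar\'e series has nonnegative coefficients.

\section{Growth near \texorpdfstring{$qt=-1$}{qt=-1}}\label{sec:growth}

For a Laurent polynomial $P(q,t)$, let $\|P\|$ be the maximum of $|P|$ on the torus $|q|=|t|=1$.

\begin{defi}
A nonzero rational function $c(q,t)$ has a \emph{pole of order} $d\in\Z$ at $(q_0,t_0)$ if, for generic real $\alpha,\beta$, the quantity $\epsilon^dc(q_0e^{\ii\alpha\epsilon},t_0e^{\ii\beta\epsilon})$ has a finite nonzero limit as $\epsilon\to0$.
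\end{defi}

This limit is a rational function of $\alpha$ and $\beta$. For a quotient of products of binomials, as in \eqref{eq:FG}, the order is the number of vanishing binomials in the denominator minus the number in the numerator.

\begin{lemma}\label{lem:growth}
Suppose that $P_N=\sum_mc_m\,m^N$ is a Laurent polynomial for all $N\geq1$, where $m$ runs over finitely many distinct monomials and the $c_m$ are nonzero rational functions. If some $c_m$ has a pole of order $d$ at $(\ii,\ii)$, then there is $\kappa>0$ such that $\|P_N\|\geq\kappa N^d$ for all large $N$.
\end{lemma}

\begin{proof}
Let $D\geq d$ be the largest of the pole orders, and let $N$ grow within a residue class modulo $4$. For generic $\alpha,\beta$, we have
\[
N^{-D}P_N(\ii e^{\ii\alpha/N},\ii e^{\ii\beta/N})\longrightarrow\sum_mr_m(\alpha,\beta)\,m(e^{\ii\alpha},e^{\ii\beta}),
\]
where the $r_m$ are rational functions, not all zero. Distinct exponentials are linearly independent over the rational functions. Hence the limit is nonzero for a suitable choice of $\alpha,\beta$.
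\end{proof}

Let $d_n$ be the sum of the first $n$ terms of the sequence
\[
0;\quad1,0;\quad2,1,0;\quad3,2,1,0;\quad4,3,2,1,0;\quad\dots
\]
Its first values are
\begin{center}
\begin{tabular}{c|ccccccccccc}
$n$&1&2&3&4&5&6&7&8&9&10&11\\\hline
$d_n$&0&1&1&3&4&4&7&9&10&10&14
\end{tabular}
\end{center}
From the fifth block on, every initial segment of a block has average at least $2$. So $d_n\geq n$ for all $n\geq7$.

\begin{prop}\label{prop:growth}
If $b_1>\dots>b_n>0$, there is $\kappa>0$ such that $\|F(Nb)\|$ and $\|G(Nb)\|$ are at least $\kappa N^{d_n}$ for all large $N$.
\end{prop}

\begin{proof}
Let $T_0=(1,q,t,q^2,qt,t^2,q^3,\dots)$. This tableau lists in increasing order the $n$ smallest cells for the linear form $\ell(q^it^j)=i+(1+\epsilon)j$, with $\epsilon>0$ small. Setting $b_{n+1}=0$, we have for any tableau
\[
\ell(z^b)=\sum_{k=1}^n(b_k-b_{k+1})\big(\ell(z_1)+\dots+\ell(z_k)\big).
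\]
This is minimised by $T_0$ alone. So no other tableau gives the same monomial $z^b$, and by Lemma~\ref{lem:growth} it suffices to show that the coefficients of $T_0$ in \eqref{eq:FG} have poles of order $d_n$ at $(\ii,\ii)$.

Consider the step at which $T_0$ adds a cell $z_k$ of total degree $j$. At this moment, the removable cells (including $z_{k-1}$) have degree $j-1$ or $j$. Hence $qt\,r/z_k$ and $qt\,z_{k-1}/z_k$ evaluate to $\ii$ or $-1$, and the corresponding binomials do not vanish. The other addable cells are the remaining cells of degree $j$, and some cells of degree $j+1$. The binomial $1-s/z_k$ vanishes exactly for the former. Their number is the $k$-th term of our sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:negut}]
In the formula for $F$, each coefficient has a pole of order $n-1$ at $(1,1)$. Substitute $(q,t)=(e^{\alpha\epsilon},e^{\beta\epsilon})$ with $\alpha,\beta$ generic, and take the constant term in $\epsilon$. This shows that the value of $F(Nb)$ at $(1,1)$ is a polynomial in $N$ of degree at most $n-1$. Since $d_n\geq n$, Proposition~\ref{prop:growth} shows that \eqref{eq:test} fails for large $N$.
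\end{proof}

\begin{remark}
The integer $d_n$ is the dimension of a family of flags of homogeneous ideals in $\C[x,y]$. Gorsky, Negu\c{t} and Rasmussen \cite{GNR} observed that flag Hilbert schemes can have more than their expected dimension. The argument above turns this excess into negative coefficients.
\end{remark}

\section{A two-sided formula for nabla}\label{sec:twosided}

\begin{defi}
A \emph{configuration} is a multiset $D$ of $n$ triples $(m_i,a_i,c_i)$, where $m_i\in\Z$ and the labels $a_i,c_i$ are positive integers. A pair $i<j$ is a \emph{diagonal inversion} if
\[
a_i\neq a_j,\qquad c_i\neq c_j,\qquad\text{and}\qquad m_i-m_j=\chi(a_i>a_j)-\chi(c_i>c_j).
\]
This condition is symmetric in $i$ and $j$, and we write $\dinv(D)$ for the number of such pairs. We also put $m^\pm=\sum_i\max(\pm m_i,0)$ and $X_aY_c=\prod_iX_{a_i}Y_{c_i}$. Finally,
\[
\aut_u(D)=\prod_k(1-u)(1-u^2)\cdots(1-u^k),
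\]
where $k$ runs over the multiplicities of the distinct triples of $D$.
\end{defi}

The following is \cite[Theorem~A]{CMnabla} for the first power of $\nabla$, with the order of the second alphabet reversed.

\begin{thm}[Carlsson and Mellit]\label{thm:CM}
We have
\[
\nabla e_n\!\left[\frac{XY}{M}\right]=\sum_{D:\ m^-=0}\frac{t^{m^+}q^{\dinv(D)}}{\aut_q(D)}\,X_aY_c.
\]
\end{thm}

In this section we derive from it a second formula, in which all configurations appear.

\begin{thm}\label{thm:twosided}
We have
\[
\nabla e_n\!\left[\frac{XY}{M}\right]=\sum_{D}\frac{t^{m^+}q^{m^-}(qt)^{\dinv(D)}}{\aut_{qt}(D)}\,X_aY_c.
\]
\end{thm}

We will show that both sums compute the character of one module. Versions of this module describe the homology of affine Springer fibres \cite{GKM,BAL}, and the second sum is a flagged variant of the monopole formula for Coulomb branches \cite{BFN}.

\subsection{A module with two descriptions}

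Give the variables $\xi_1,\dots,\xi_n$ weight $t$, and the variables $\eta_1,\dots,\eta_n$ weight $q$. Let
\[
\cS=\Big\{\sum_{\sigma}g_\sigma\,\sigma\in\C[\xi,\eta]\rtimes\Sn\ \Big|\ g_\sigma\equiv g_{(ij)\sigma}\bmod(\xi_i-\xi_j,\,\eta_i-\eta_j)\text{ for all }\sigma,i,j\Big\}.
\]
It is bigraded and stable under left and right multiplication by $\Sn$.

Let $W=\Z^n\rtimes\Sn$. We write its elements as $w=\xi^m\sigma$, and put $\sgn(w)=\sgn(\sigma)$. The element $w$ acts on $\R^n$ by $p\mapsto m+\sigma p$. The \emph{walls} are the hyperplanes $p_i-p_j=k$ with $k\in\Z$. Those with a given pair $\{i,j\}$ are the \emph{$ij$-walls}, and their reflections generate a subgroup $W_{ij}$. Let $\mathcal A=\{0<p_1<\dots<p_n<1\}$, and give $W$ the Bruhat order based at the alcove containing $\mathcal A$. We call $w$ \emph{$ij$-minimal} if no $ij$-wall separates $\mathcal A$ from $w\mathcal A$, that is, if
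\begin{equation}\label{eq:minimal}
m_i-m_j=\chi(i>j)-\chi(\sigma^{-1}i>\sigma^{-1}j).
\end{equation}
Each coset $W_{ij}w$ has exactly one $ij$-minimal element, which is its Bruhat minimum.

We now choose variables $\zeta_1,\dots,\zeta_n$ in one of two ways:
\[
\text{(I)}\quad\zeta_i=\eta_i,\qquad\qquad\text{(II)}\quad\zeta_i=\xi_i\eta_i.
\]
Once the $\xi_i$ are inverted, the ideals $(\xi_i-\xi_j,\eta_i-\eta_j)$ and $(\xi_i-\xi_j,\zeta_i-\zeta_j)$ coincide. So in both cases $\cS$ consists of the finite sums $\sum_{w\in W}g_w(\zeta)\,w$ with polynomial coefficients that satisfy
\begin{equation}\label{eq:gkm}
\sum_{u\in W_{ij}w}\sgn(u)\,g_u\equiv0\pmod{\zeta_i-\zeta_j}\qquad\text{for all }w,i,j,
\end{equation}
and that involve no negative power of the $\xi_i$ when written in terms of $\xi$ and $\eta$. We call this last requirement the \emph{boundary condition}. In case (I), it says that $g_w=0$ unless $m\in\N^n$; we then only consider such $w$, which form a lower set for the Bruhat order. In case (II), it says that $g_w$ is divisible by $\prod_i\zeta_i^{\max(-m_i,0)}$.

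\subsection{Folded paths}

The construction below adapts the straight-line paths used by Webster for Coulomb branch algebras \cite{Webster}.

\begin{lemma}\label{lem:fold}
For each $w=\xi^m\sigma$ under consideration, there is an element $\Xi_w\in\cS$ supported on $\{u\leq w\}$, whose coefficient at $w$ is
\begin{equation}\label{eq:leading}
\pm\prod_i\zeta_i^{\max(-m_i,0)}\prod_{\substack{i<j\\ w\text{ is $ij$-minimal}}}(\zeta_i-\zeta_j).
\end{equation}
\end{lemma}

\begin{proof}
An \emph{affine root} is a function $\rho=p_i-p_j+k$ with $i\neq j$ and $k\in\Z$, and we put $\bar\rho=\zeta_i-\zeta_j$. Choose a generic segment from a point of $\mathcal A$ to a point of $w\mathcal A$, parametrised linearly by $\tau\in[0,1]$. A \emph{folding} $\pi$ is obtained by following the segment and choosing, each time a wall is met, whether to reflect the rest of the path in that wall. It ends in $u(\pi)\mathcal A$ for some $u(\pi)\in W$. By the subword property, $u(\pi)<w$ unless $\pi$ is the segment itself. Let $\wt(\pi)$ be the product of the following factors:
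\begin{enumerate}[(a)]
\item $1/\bar\rho$ each time $\pi$ meets a wall $\rho=0$, where $\rho$ is chosen positive just before;
\item $\bar\rho$ each time $\rho(\pi(\tau))-\tau$ passes from negative to positive, for an affine root $\rho$;
\item $\zeta_i$ each time the $i$-th coordinate of $\pi$ crosses an integer downwards.
\end{enumerate}
Define
\[
\Xi_w=\prod_{i<j}(\zeta_i-\zeta_j)\sum_\pi\wt(\pi)\,u(\pi).
\]
If the segment crosses $k\geq1$ of the $ij$-walls, it receives $k$ factors $\pm(\zeta_i-\zeta_j)^{-1}$ from (a) and $k-1$ factors $\pm(\zeta_i-\zeta_j)$ from (b). If it crosses none, it receives no such factor. This gives \eqref{eq:leading}.

Fix $i<j$. Call a rational function \emph{regular} if it has no pole along $\zeta_i=\zeta_j$, and let $\mathcal R$ be the ring of combinations of elements of $W_{ij}$ with regular coefficients. Group together the foldings that differ only by their choices at $ij$-walls. Each group has a unique member $\pi$ that crosses all the $ij$-walls it meets, say $\rho_1=0,\dots,\rho_k=0$. The group contributes
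\[
h_0\,\partial_1h_1\,\partial_2\cdots\partial_kh_k\;u(\pi),\qquad\text{where }\partial_l=\bar\rho_l^{\,-1}(1+s_l).
\]
Here $s_l$ is the reflection in the $l$-th wall, and the regular function $h_l$ collects the factors arising between two consecutive meetings. If the walls $\rho_l=0$ and $\rho_{l+1}=0$ coincide, then
\[
\partial_lh_l\partial_{l+1}=\frac{h_l-s_l(h_l)}{\bar\rho_l}\,\partial_{l+1}\in\mathcal R\,\partial_{l+1}.
\]
If they differ, then one of $\pm\rho_l$ goes from $0$ to $1$ between the two meetings. By (b), the function $h_l$ vanishes along $\zeta_i=\zeta_j$, so that $\partial_lh_l\in\mathcal R$. By induction, the contribution of the group lies in $\mathcal R\,\partial_k\mathcal R\,u(\pi)$, or in $\mathcal R\,u(\pi)$ if $k=0$. After multiplication by $\zeta_i-\zeta_j$, it has regular coefficients. It also satisfies \eqref{eq:gkm}, because taking the signed sum of the coefficients modulo $\zeta_i-\zeta_j$ is a ring homomorphism on $\mathcal R$ that kills $1+s_k$ and $\zeta_i-\zeta_j$. Thus $\Xi_w$ has polynomial coefficients and satisfies \eqref{eq:gkm}.

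In case (I), the boundary condition holds because of the support. For case (II), observe that a folding ending in $\xi^{m'}\sigma'\mathcal A$ receives at least $\max(-m'_i,0)$ factors $\zeta_i$ from (c), and that its denominators are coprime to $\zeta_i$.
\end{proof}

\subsection{Comparison of the two descriptions}

\begin{proof}[Proof of Theorem~\ref{thm:twosided}]
Fix two compositions $\alpha,\gamma$ of $n$. We compute the Hilbert series of the elements of $\cS$ that are invariant under the Young subgroups $\mathfrak S_\alpha$ on the left and $\mathfrak S_\gamma$ on the right. To $w=\xi^m\sigma$ we attach the triples $(m_i,a_i,c_i)$, where $a_i$ is the block of $\alpha$ containing $i$ and $c_i$ is the block of $\gamma$ containing $\sigma^{-1}i$. This identifies the double cosets $\mathfrak S_\alpha w\mathfrak S_\gamma$ with the configurations $D$ such that $X_aY_c=X^\alpha Y^\gamma$.

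Enumerate the double cosets compatibly with the Bruhat order, and filter $\cS$ accordingly by support. We claim that the subquotient indexed by $D$ consists of the families $(g_u)_{u\in D}$ that satisfy
\begin{itemize}
\item the boundary condition;
\item condition \eqref{eq:gkm}, summed over $D\cap W_{ij}w$, for each $ij$-minimal $w\in D$.
\end{itemize}
These conditions are necessary, since for such a $w$ the coset $W_{ij}w$ meets no earlier double coset. Conversely, take a family satisfying them, and let $w$ be maximal in its support. Then $g_w$ is divisible by \eqref{eq:leading}, so we can cancel it with a multiple of $\Xi_w$. Repeating this step proves the claim.

An invariant family is determined by a single coefficient $g_w$, which must be invariant under permutations of indices carrying equal triples. Consider a pair $i<j$. If $a_i=a_j$ or $c_i=c_j$, then multiplication by a transposition on the left or on the right pairs off the terms of \eqref{eq:gkm}, and the condition is automatic. Otherwise $D\cap W_{ij}w=\{w\}$, as any other element of the coset changes the multiset of triples. By \eqref{eq:minimal}, the element $w$ is then $ij$-minimal exactly when $(i,j)$ is a diagonal inversion. The conditions at the other elements of $D$ are translates of those at $w$. Hence the possible coefficients are
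\[
g_w=h\cdot\prod_i\zeta_i^{\max(-m_i,0)}\prod_{\text{diagonal inversions}}(\zeta_i-\zeta_j),
\]
where $h$ is any polynomial invariant under permutations of indices carrying equal triples.

Taking invariants is exact, so we may add up the Hilbert series of these spaces. In case (I) each $\zeta_i$ has weight $q$, and we obtain the coefficient of $X^\alpha Y^\gamma$ in the sum of Theorem~\ref{thm:CM}. In case (II) it has weight $qt$, and we obtain the coefficient in the sum of Theorem~\ref{thm:twosided}.
\end{proof}

\begin{example}
For $n=2$, the coefficient of $X_1X_2Y_1Y_2$ in either sum is $2/M^2-1/M$.
\end{example}

\section{Counting ideals}\label{sec:ideals}

We now prove Theorem~\ref{thm:main}. Throughout this section, $K=\F((x))$ and $q=1/(Qt)$. For $g\in\GL_n(K)$, we denote by $\nu(g)$ the valuation of $\det g$. Haar measures on $\GL_n(K)$ and $\gl_n(K)$ are normalised so that $\GL_n(O)$ has volume $1$, and on $K^n$ so that $O^n$ has volume $1$.

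\subsection{Ideals as lattices}

The group $\GL_n(K)$ acts on pairs $(A,v)\in\gl_n(K)\times K^n$. For a monic $f\in K[y]$ of degree $n$, let $(A_f,v_f)$ consist of its companion matrix and the first basis vector.

\begin{defi}
A \emph{test function} is a locally constant function $\phi(A,v)$ with compact support. We put
\[
I_f(\phi;t)=\int_{\GL_n(K)}\phi\big(g^{-1}\cdot(A_f,v_f)\big)\,t^{-\nu(g)}\,dg.
\]
Two $\C[t^{\pm1}]$-linear combinations of test functions are \emph{equivalent} if they have the same integral $I_f$ for all monic $f\in O[y]$. A test function is \emph{basic} if it is supported on $\gl_n(O)\times O^n$ and depends there only on $A\bmod x$.
\end{defi}

If $(A,v)=g^{-1}\cdot(A_f,v_f)$, then $g^{-1}$ has columns $v,Av,\dots,A^{n-1}v$. It follows that $I_f(\phi;t)$ is a Laurent series in $t$, whose coefficients are integrals over compact sets and are locally constant in $f$. Translating $\phi$ by a group element multiplies $I_f$ by a power of $t$, and averaging $\phi$ over a compact subgroup leaves $I_f$ unchanged.

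We need two test functions with values in symmetric functions. The first is the basic function $\phi^0=\Fl_{A\bmod x}$. The second, $\phi^1$, is supported on $x^{-1}\gl_n(O)\times O^n$. Writing $B=xA\bmod x$, its coefficient of $X^\alpha$ is
\[
\phi^1_\alpha=Q^{\sum_i\binom{\alpha_i}2}\cdot\#\{\text{flags of type $\alpha$ in $\F^n$ with }BE_i\subseteq E_{i-1}\text{ for all }i\}.
\]
When $B$ is nilpotent, we have $\phi^1=\omega\Fl_B$. Indeed, Macdonald's isomorphism from the Hall algebra to symmetric functions sends the sum of all modules of length $k$ to $h_k$, and the semisimple one to $Q^{-\binom k2}e_k$ \cite[III.3--4]{Macdonald}.

\begin{lemma}\label{lem:lattices}
For monic $f\in O[y]$, we have $I_f(\phi^0;t)=\cZ_f$ and $I_f(\phi^1;t)=t^{-\binom n2}\omega\cZ_{f^+}$.
\end{lemma}

\begin{proof}
The $R_f$-module $\Hom_O(R_f,O)$ is free of rank one. So $I\mapsto\Lambda=\Hom_O(I,O)$ identifies the ideals of colength $l$ with the $A_f$-stable lattices that contain $O^n=O[A_f]v_f$ with colength $l$. The endomorphisms of $I/xI$ and $\Lambda/x\Lambda$ are transposes of each other, hence similar. Writing $\Lambda=gO^n$ gives the first identity.

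For the second, apply the same description to the cyclic pair $(xA_f,v_f)$. Its characteristic polynomial is $f^+\equiv y^n\bmod x$, and $O[xA_f]v_f$ has colength $\binom n2$ in $O^n$.
\end{proof}

Theorem~\ref{thm:main} thus says that $\phi^1$ is equivalent to $Q^{\binom n2}\nabla\omega\phi^0$.

\subsection{Reduction to basic functions}

\begin{prop}\label{prop:descent}
Each $\phi^1_\alpha$ is equivalent to a $\C[t^{\pm1}]$-linear combination of basic functions.
\end{prop}

The proof follows the descent method used for homogeneity theorems on $p$-adic Lie algebras, see \cite{DeBacker}. To handle the vector $v$, we use a filtration due to Achar and Henderson \cite{AH}, whose properties we prove for completeness.

\begin{lemma}\label{lem:AH}
Let $A$ be an endomorphism of a finite-dimensional space $E$ over an algebraically closed field, and let $v\in E$. Let $\mathcal C$ be the algebra of endomorphisms commuting with $A$, and let $V=\mathcal Cv$.
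\begin{enumerate}[(i)]
\item Suppose that $A$ is nilpotent. Put $V^j=A^jV$ for $j\in\Z$, meaning the preimage if $j<0$. Let $\mathfrak p$ and $\mathfrak n$ be the spaces of endomorphisms sending each $V^j$ into $V^j$ and into $V^{j+1}$, respectively. Then $\theta\mapsto([\theta,A],\theta v)$ maps $\mathfrak p$ onto $\mathfrak n\times V$.
\item For any $A$, the set $(A+\Hom(E/V,V))\times V$ lies in the closure of the orbit of $(A,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Split $E$ into Jordan blocks of sizes $\lambda_1\geq\lambda_2\geq\cdots$. As $V$ is $\mathcal C$-stable, it is the sum of its intersections with the blocks, of dimensions $\mu_i$ say. The algebra $\mathcal C$ contains an injection from block $i+1$ into block $i$, and a surjection in the other direction. Hence both $\mu$ and $\lambda-\mu$ are partitions. The dimensions of the $V^j/V^{j+1}$ are their column lengths, which together are the column lengths of $\lambda$. So $\dim\mathfrak p-\dim\mathfrak n=\sum_j(\lambda'_j)^2=\dim\mathcal C$. Since $\mathcal C\subseteq\mathfrak p$, the map $\theta\mapsto[\theta,A]$ sends $\mathfrak p$ onto $\mathfrak n$. Its kernel $\mathcal C$ sends $v$ onto $V$.

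(ii) For nilpotent $A$, part (i) shows that the orbit is dense in $\mathfrak n\times V$, which contains our set. In general, conjugation by $1+\Hom(E/V,V)$ removes the components of an element of $\Hom(E/V,V)$ between distinct generalised eigenspaces of $A$. We then apply the nilpotent case to each generalised eigenspace.
\end{proof}

For $p\in\R^n$, assign degree $k+p_i$ to a term $x^k$ in coordinate $i$ of a vector, and degree $k+p_i-p_j$ to a term $x^k$ in entry $(i,j)$ of a matrix. For $r\in\R$, let $L(p,r)$ be the lattice of pairs $(A,v)$ such that all terms of $A$ have degree $\geq r$ and all terms of $v$ have degree $\geq0$. Define $L^+(p,r)$ in the same way with strict inequalities. A test function has \emph{level} $r$ if, for some $p$, it is supported on $L(p,r)$ and constant on the cosets of $L^+(p,r)$. For instance, $\phi^1_\alpha$ has level $-1$.

Grade $E=\F^n$ by $\R/\Z$, giving the $i$-th basis vector degree $p_i$. Setting $x=1$ identifies $L(p,r)/L^+(p,r)$ with the space of pairs $(\bar A,\bar v)$, where $\bar A$ is a homogeneous endomorphism of degree $r$ and $\bar v$ lies in the part $E_0$ of degree $0$. The group $\Gamma$ of graded automorphisms of $E$ lifts to a finite subgroup of $\GL_n(K)$, made of homogeneous matrices of degree $0$. Up to equivalence, we may thus restrict to $\Gamma$-invariant functions. The stabiliser of a pair is an open subset of an affine space, hence connected. By Lang's theorem, two pairs that are conjugate over $\bar\F$ are then conjugate over $\F$.

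\begin{proof}[Proof of Proposition~\ref{prop:descent}]
\emph{Step 1: from level $r$ to lattices.} Consider a $\Gamma$-invariant function of level $r$, with $-1\leq r<0$. If the characteristic polynomial of $A$ lies in $O[y]$, the powers of $A$ are bounded, and this forces $\bar A$ to be nilpotent. So we may suppose that the function is supported on nilpotent pairs.

For such a pair, the filtration of Lemma~\ref{lem:AH}(i) is graded and defined over $\F$. Let $U$ be the space of homogeneous pairs, of the same degrees, lying in $\mathfrak n\times V$. The surjection of the lemma respects degrees, so over $\bar\F$ the $\Gamma$-orbit of $(\bar A,\bar v)$ is dense in $U$. The $\Gamma$-average of the indicator function of $U$ is therefore a positive constant on this orbit, and is otherwise supported on nilpotent orbits of smaller dimension. By induction on the dimension, these averages span the invariant functions on nilpotent pairs.

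After conjugating by $\Gamma$, there are integers $j_i$ such that $V^j$ is spanned by the basis vectors with $j_i\geq j$. The preimage of $U$ in $L(p,r)$ is then
\[
L=L\big(p+\epsilon(j_1,\dots,j_n),\;r+\epsilon\big)\qquad\text{for small }\epsilon>0.
\]
So our function is equivalent to a combination of indicator functions of such lattices.

\emph{Step 2: raising the level.} The lattice $L$ is defined by lower bounds $k_{ij}$ and $k_i$ on the valuations of the entries of $A$ and $v$, with $k_{ii}=0$. We have $L^+(p',r')\subseteq L\subseteq L(p',r')$ if and only if
\[
0\leq k_{ij}+p'_i-p'_j-r'\leq1\qquad\text{and}\qquad0\leq k_i+p'_i\leq1\qquad\text{for all }i,j.
\]
These inequalities define a polytope on which $r'\leq0$, and which has a point with $r'=r+\epsilon$. At a vertex maximising $r'$, Cramer's rule gives $r'\in\frac1d\Z$ for an integer $d$ that depends only on $n$. So the indicator function of $L$ has a level $r'\in\frac1d\Z$ with $r<r'\leq0$. After finitely many rounds of Steps 1 and 2, we reach level $0$.

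\emph{Step 3: level $0$.} Given a pair $(\bar A,\bar v)$, define $V\subseteq E_0$ by applying Lemma~\ref{lem:AH} to $E_0$, and let $U=(\bar A+\Hom(E_0/V,V))\times V$. By part (ii) of the lemma and the same induction as in Step 1, the averages of the indicator functions of these sets span all invariant functions. We may suppose that $V$ is a coordinate subspace. Define $p'$ by slightly decreasing $p_i$ for the basis vectors of $E_0$ outside $V$. On the preimage of $U$, the only condition on $v$ is that its terms have degree $\geq0$ for $p'$. The conditions on $A$ are that its terms have degree $\geq0$ for $p'$, and that its part of degree $0$ is prescribed. Translating by a diagonal matrix of powers of $x$, we may arrange that $0\leq p'_i<1$. The indicator function of the preimage is then basic.
\end{proof}

\subsection{A scalar product}

From now on, $t$ is a complex number with $|t|=Q^{-1/2}$, so that $q=\bar t$.

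\begin{defi}
For test functions $\phi,\psi$, put
\[
(\phi,\psi)=\int_{\GL_n(K)}t^{-\nu(g)}\int\phi\big(g^{-1}\cdot(A,v)\big)\,\psi(A,v)\,dA\,dv\;dg.
\]
\end{defi}

The map $(h,f)\mapsto h^{-1}\cdot(A_f,v_f)$ is an isomorphism of varieties onto the open set of cyclic pairs. The volume form $dA\,dv$ vanishes nowhere and transforms by the determinant. It therefore pulls back to $\kappa\,Q^{\nu(h)}dh\,df$ for some constant $\kappa>0$. As $(Qt)^{\nu(h)}=q^{-\nu(h)}$, we obtain
\begin{equation}\label{eq:parseval}
(\phi,\psi)=\kappa\int I_f(\phi;t)\,I_f(\psi;q)\,df,
\end{equation}
provided that the integrals converge absolutely.

\begin{prop}\label{prop:kernel}
The following integrals converge absolutely, and
\[
\big(\phi^0[X],\phi^0[Y]\big)=h_n\!\left[\frac{XY}M\right],\qquad\qquad\big(\phi^1[X],\phi^0[Y]\big)=Q^{\binom n2}\,\nabla e_n\!\left[\frac{XY}M\right].
\]
\end{prop}

\begin{proof}
Let $\fq_\alpha\subseteq\gl_n(O)$ be the ring of matrices preserving the standard flag of type $\alpha$ modulo $x$, and let $\fq_\alpha^+$ be its radical. The coefficient $\phi^0_\alpha$ is the $\GL_n(O)$-average of the indicator function of $\fq_\alpha\times O^n$, divided by the volume of $\fq_\alpha^\times$. The same holds for $\phi^1_\alpha$, with the lattice $x^{-1}\fq_\alpha^+\times O^n$ and an extra factor $Q^{\sum\binom{\alpha_i}2}$. Summing over the double cosets $\fq_\gamma^\times g\,\fq_\alpha^\times$, we get
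\begin{equation}\label{eq:cosets}
(\phi^0_\alpha,\phi^0_\gamma)=\sum_gt^{-\nu(g)}\,\mathrm{vol}(O^n\cap gO^n)\,\frac{\mathrm{vol}(\fq_\gamma\cap g\fq_\alpha g^{-1})}{\mathrm{vol}\big((\fq_\gamma\cap g\fq_\alpha g^{-1})^\times\big)}.
\end{equation}
By the affine Bruhat decomposition, these double cosets correspond to the configurations $D$ with $X_aY_c=X^\alpha Y^\gamma$. In a suitable basis of $O^n$, we have $gO^n=\bigoplus_ix^{-m_i}O$. The rings $\fq_\gamma$ and $g\fq_\alpha g^{-1}$ are then given by the lower bounds
\[
k_{ij}=\chi(c_i>c_j)\qquad\text{and}\qquad k'_{ij}=m_j-m_i+\chi(a_i>a_j)
\]
on the valuations of the entries. The first two factors in \eqref{eq:cosets} give $t^{m^+-m^-}Q^{-m^-}=t^{m^+}q^{m^-}$. The semisimple quotient of $\fq_\gamma\cap g\fq_\alpha g^{-1}$ is a product of matrix algebras, whose sizes are the multiplicities in $D$. So the last factor is $1/\aut_{qt}(D)$. Summing over $D$ gives the first identity, because
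\[
\frac1{1-qt}\Big(\frac1{1-t}+\frac q{1-q}\Big)=\frac1M.
\]

For $\phi^1_\alpha$, the bound $k'_{ij}$ in the numerator of \eqref{eq:cosets} is lowered by $1$ whenever $a_i\neq a_j$. This multiplies the volume by $Q$ exactly when $k'_{ij}>k_{ij}$. Take an unordered pair with $a_i\neq a_j$, so that $k'_{ij}+k'_{ji}=1$.
\begin{itemize}
\item If $c_i=c_j$, then $k_{ij}=k_{ji}=0$, and exactly one of the two entries gains a factor $Q$.
\item If $c_i\neq c_j$, then $k_{ij}+k_{ji}=1$. Exactly one entry gains a factor $Q$, unless $k'_{ij}=k_{ij}$, in which case neither does. This exception is the definition of a diagonal inversion.
\end{itemize}
The extra factor accounts for the pairs with $a_i=a_j$. In total, the term of $D$ is multiplied by $Q^{\binom n2}(qt)^{\dinv(D)}$, and Theorem~\ref{thm:twosided} gives the second identity. Both sums converge absolutely since $|q|=|t|<1$.
\end{proof}

We identify basic functions with functions on $\gl_n(\F)$. Let $\mathcal P$ be the span of the $\phi^0_\gamma$. The Cauchy kernel $h_n[XY/M]$ is nondegenerate, so $\dim\mathcal P$ is the number of partitions of $n$.

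\begin{lemma}\label{lem:fourier}
If a function $\psi$ on $\gl_n(\F)$ is orthogonal to $\mathcal P$ for the counting measure, then $(\phi^0,\psi)=(\phi^1,\psi)=0$.
\end{lemma}

\begin{proof}
By averaging, we may suppose that $\psi$ is invariant under conjugation. Let $H\subseteq\gl_n(\F)$ be a subspace containing a Borel subalgebra. The Fourier transform of its indicator function, for the trace form, is supported on nilpotent matrices. This applies in particular to parabolic subalgebras. Comparing dimensions, we see that $\mathcal P$ is the space of all invariant functions whose Fourier transform has nilpotent support. Hence $\psi$ sums to zero over every such $H$.

For each $g$, the inner integral defining $(\phi^0_\alpha,\psi)$ or $(\phi^1_\alpha,\psi)$ is a combination of such sums. Indeed, $x^{-1}\fq_\alpha^+\supseteq\fq_\alpha$, and the bounds $k'_{ij}$ above show that the reduction of $\gl_n(O)\cap g\fq_\alpha g^{-1}$ modulo $x$ is a parabolic subalgebra.
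\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi$ be a coefficient of $\phi^1-Q^{\binom n2}\nabla\omega\phi^0$, and fix $t$ on the circle $|t|=Q^{-1/2}$. Proposition~\ref{prop:kernel} gives $(\phi,\psi)=0$ for $\psi\in\mathcal P$. By Lemma~\ref{lem:fourier}, this holds for all basic $\psi$. By Proposition~\ref{prop:descent}, there is a basic $\psi$ such that $I_f(\phi;t)=I_f(\psi;t)$ for $f\in O[y]$. Basic functions have $I_f=0$ for $f\notin O[y]$, so \eqref{eq:parseval} gives
\[
0=(\phi,\bar\psi)=\kappa\int_{f\in O[y]}|I_f(\phi;t)|^2\,df.
\]

Every basic function is bounded by a multiple of $\phi^0_{(n)}$, so these integrals converge absolutely by Proposition~\ref{prop:kernel}. Moreover $I_f(\phi^0_{(n)};|q|)\geq1$ for $f\in O[y]$. By \eqref{eq:parseval}, the Laurent series $I_f(\phi;t)$ therefore converges absolutely in $L^1(df)$ on our circle. Its sum is zero at every point of the circle, so each of its coefficients vanishes for almost all $f\in O[y]$. These coefficients are locally constant, hence they vanish for all $f\in O[y]$. We conclude by Lemma~\ref{lem:lattices}.
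\end{proof}

\section{Conclusion and future directions}\label{sec:conclusion}

It remains to combine Theorem~\ref{thm:main} with the estimate of Section~\ref{sec:growth}. For $b_1>\dots>b_n>0$, let $C_b$ be the singularity $\prod_i(y-x^{b_i})=0$, and put $\delta=\sum_i(i-1)b_i$. Its Hilbert schemes are defined over $\Z$.

\begin{prop}\label{prop:count}
There are polynomials $P_l\in\Z[Q]$ such that $\#C_b^{[l]}(\F_Q)=P_l(Q)$ for all prime powers $Q$. They are given by
\begin{equation}\label{eq:count}
\sum_{l\geq0}P_l(Q)\,t^l=\frac{q^{-\delta}\,G(b)}{(1-t)^n},\qquad\text{where }q=\frac1{Qt}.
\end{equation}
\end{prop}

\begin{proof}
The operation $f\mapsto f^+$ adds $1$ to every $b_i$. After undoing it $b_n$ times, the last factor becomes $y-1$, which is coprime to the others modulo $x$. By induction, Theorem~\ref{thm:main} and \eqref{eq:mult} give
\[
\omega\cZ_{\prod_i(y-x^{b_i})}=\frac{q^{-\delta}}{(1-t)^n}\,\nabla^{b_n}e_1\nabla^{b_{n-1}-b_n}e_1\cdots\nabla^{b_1-b_2}e_1.
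\]
Take the scalar product with $e_n$ and apply \eqref{eq:Gnabla}. The coefficient of $t^l$ lies in $\Z[Q^{\pm1}]$ and is an integer at every prime power, so it is a polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ors}]
Take $n=8$ and $b=N(8,7,\dots,1)$. By a theorem of Katz \cite{Katz}, if a scheme of finite type over $\Z$ has $P(Q)$ points over every $\F_Q$, then its complex fibre has weight polynomial $P(u^2)$. So we must show that some $P_l$ has a negative coefficient.

We first bound $P_l(1)$. At $qt=1$, we have $\Ht_\mu=s_\mu[\frac X{1-q}]/s_\mu[\frac1{1-q}]$. The Pieri rule for Schur functions and the hook formula then turn \eqref{eq:count} into
\[
\sum_{l\geq0}P_l(1)\,t^l=\sum_T\frac{\pm t^{e_T}}{\prod_h(1-t^h)}.
\]
Here $h$ runs over the eight hook lengths of the shape of $T$, and $e_T$ is an integer with $|e_T|=O(N)$. By \eqref{eq:FG}, the polynomial $q^{-\delta}G(b)$ in $Q$ and $t$ has $t$-degree at most $cN$, for a constant $c$. For $l\leq cN$, the last display gives $|P_l(1)|=O(N^7)$.

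Suppose that all the $P_l$ have nonnegative coefficients. If $|q|=|t|=1$, then $|Q|=1$ and $|P_l(Q)|\leq P_l(1)$. Multiplying \eqref{eq:count} by $(1-t)^8$, we obtain
\[
\|G(b)\|\leq2^8\sum_{l\leq cN}P_l(1)=O(N^8).
\]
As $d_8=9$, this contradicts Proposition~\ref{prop:growth} for large $N$. In particular, Conjecture~\ref{conj:ors} fails for $C_b$.
\end{proof}

A variety paved by affine spaces has a nonnegative weight polynomial, so the Hilbert scheme of Theorem~\ref{thm:ors} has no such paving. Several questions are left open by our arguments.
\begin{itemize}
\item Conjecture~\ref{conj:ors} might be repaired by replacing the weight polynomial with the ordinary Poincar\'e polynomial. Our proof says nothing against this variant.
\item Our singularities have eight branches, and we do not know whether an irreducible counterexample exists. A version of Theorem~\ref{thm:main} for weighted blow-ups would be the natural tool.
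\item We have not made $N$ explicit, and our test does not settle Conjecture~\ref{conj:negut} for $n=5$ and $n=6$.
\end{itemize}

Finally, the two sums of Section~\ref{sec:twosided} are elementary, but we compared them through a module.

\begin{problem}
Expand the denominators in Theorems~\ref{thm:CM} and~\ref{thm:twosided} as generating functions of partitions, and find an explicit weight-preserving bijection between the two resulting sets.
\end{problem}

The second sum is visibly symmetric under exchanging $q$ with $t$ and $X$ with $Y$, by the map $(m,a,c)\mapsto(-m,c,a)$. Such a bijection would carry this involution over to the first sum.

\end{document}
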